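\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Tr}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]

\title{Bulk Universality of Parametric and Multi-Time Correlations for Complex Non-Hermitian Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the response of the bulk eigenvalues of an $N\times N$ matrix with i.i.d.\ complex entries to perturbations of norm $O(N^{-1/2})$. For a finite family of deterministic perturbations, we prove that the local eigenvalue processes converge jointly to a universal limit, and we compute all of its correlation functions. The limit depends only on the Hilbert--Schmidt geometry of the family. As a special case we obtain the bulk scaling limit of non-Hermitian Brownian motion, in the sense of finite-dimensional distributions.
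\end{abstract}

\section{Introduction}
When a random matrix depends on a parameter its eigenvalues move, and one can ask whether their motion on the scale of the mean spacing is universal. For Hermitian matrices the basic model is Dyson's Brownian motion \cite{Dyson}. Its bulk limit is an infinite system of interacting particles \cite{Spohn}, whose multi-time correlations are given by the extended sine kernel \cite{NF}. Simons and Altshuler \cite{SA} found that, after one rescaling, such correlations describe the response of disordered and chaotic systems to an external parameter.

The non-Hermitian problem is harder, because the eigenvalues of a matrix Brownian motion are not an autonomous diffusion. Their quadratic variations are eigenvector overlaps \cite{BD,GW}, and no determinantal structure across different times is known. Bourgade and Dubach \cite{BD} found the law of the overlap that governs the motion at very short times. Bourgade, Cipolloni and Huang \cite{BCH} proved that the space-time fluctuations are Gaussian on macroscopic and mesoscopic scales. On the microscopic scale, Fyodorov and Lacroix-A-Chez-Toine \cite{FL} recently computed the parametric two-point function of Ginibre matrices by the replica method. To our knowledge it has remained open to prove that the microscopic limit exists, to find its higher correlations, and to show that it is universal. We settle these three questions for matrices with i.i.d.\ complex entries.

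For a single value of the parameter, bulk universality is a theorem of Maltsev and Osman \cite{MO}, later extended to real and to sparse matrices \cite{DY,OsmanReal,OsmanSparse}. They follow the three-step strategy of \cite{EPRSY}, as do we:
\begin{enumerate}
\item local laws for the Hermitisation, which we quote from \cite{CEHS,CESmeso};
\item the limit for Gauss-divisible matrices $A+\sqrt{t}G$;
\item removal of the Gaussian component by matching moments, as in \cite{TV15}.
\end{enumerate}

The main work is in the second step, and its starting point is the idea of \cite{MO}. There, a partial Schur decomposition puts $k$ chosen eigenvalues on the diagonal. The Gaussian density factorises in the new variables and the Jacobian is a product of characteristic polynomials, whose expectation has a dual form as an integral over $k\times k$ matrices. In our problem the $k$ eigenvalues belong to different matrices, which have no common invariant subspace. We use instead the span of one eigenvector from each matrix. The eigenvectors are described inside their span by a triangular matrix $T$, which in general can no longer be integrated out and survives as a non-compact variable in the limiting formula. We control the region of large $T$ by a convexity argument of the kind introduced by Kempf and Ness \cite{KN}.

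Partial Schur decompositions were used to compute eigenvalue densities in \cite{EKS,FK}. They can also be viewed as Kac--Rice formulas for eigenpairs, a viewpoint developed by Fyodorov \cite{Fyo} and applied to band matrices by Han \cite{Han}. The duality for characteristic polynomials that we need is a variant of those in \cite{Grela,LZ}. The use of Fischer's inequality to localise the dual integral, and the Fourier representation of integrals over the Stiefel manifold, are taken from \cite{MO}.

\section{Main Results}
We write $\mbf{M}_N$ for the complex $N\times N$ matrices, $\mbf{U}_k$ for the unitary group and $\mbf{T}_k$ for the upper triangular $k\times k$ matrices with unit diagonal. The measure $dU$ on $\mbf{U}_k$ is the Haar probability measure, and $dT$ is Lebesgue measure on the entries above the diagonal. We write $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms, and $\Tr{A}=N^{-1}\tr A$. Inner products are antilinear in the first argument. A Ginibre matrix has i.i.d.\ centred complex Gaussian entries of variance $1/N$.

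Given a random $M\in\mbf{M}_N$ and $D_1,\dots,D_m\in\mbf{M}_N$, let $\zeta_{p,1},\dots,\zeta_{p,N}$ be the eigenvalues of $M+N^{-1/2}D_p$ multiplied by $\sqrt{N}$, and put $\mc{P}^N_p=\sum_j\delta_{\zeta_{p,j}}$. For $\mbf{p}\in\{1,\dots,m\}^k$ the joint correlation function is defined by
\begin{equation}\label{eq:rhodef}
\E\sum f(\zeta_{p_1,j_1},\dots,\zeta_{p_k,j_k})=\int_{\C^k}f(\zeta)\rho^{\mbf{p}}_N(\zeta)\,d\zeta ,
\end{equation}
where the sum is over $j_1,\dots,j_k$ such that the pairs $(p_a,j_a)$ are distinct.

We next define the limit. Let $e\neq0$ and $\xi_1,\dots,\xi_k$ be vectors in a complex Hilbert space, with the $\xi_a$ distinct. Put $\theta_{ab}=\xi_b-\xi_a$ for $a\neq b$ and $\theta_{aa}=e$. With $Q=T^*T$, set
\begin{multline}\label{eq:R}
R_k(\xi;e):=c_k\int_{\mbf{T}_k}\int_{\mbf{U}_k}\exp\Big\{\sum_{a,b}\big(|U_{ab}|^2-Q_{ab}(Q^{-1})_{ba}\big)(\xi_a,\xi_b)\Big\}\\
\times\frac{\det\big[U_{aa'}Q_{bb'}(\theta_{ab},\theta_{a'b'})\big]}{(\det U)^k}\,dU\,dT ,
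\end{multline}
where $c_k^{-1}=\pi^{k(k+1)/2}\prod_{j=1}^{k-1}j!$. The determinant has size $k^2$, with rows indexed by $(a,b)$ and columns by $(a',b')$. The integral converges absolutely by Lemma \ref{lem:T} below. The matrices $(|U_{ab}|^2)$ and $(Q_{ab}(Q^{-1})_{ba})$ have row and column sums equal to one, so $R_k$ is unchanged when all the $\xi_a$ are translated by the same vector.

For deterministic $A\in\mbf{M}_N$ and $\eta>0$ let
\[
H=(\eta^2+AA^*)^{-1},\qquad \wt{H}=(\eta^2+A^*A)^{-1},
\]
and for $B,B'\in\mbf{M}_N$ define
\begin{gather*}
\alpha(B,B')=\eta^2\Tr{B^*HB'\wt{H}},\qquad \beta(B)=\eta\Tr{A^*H^2B},\qquad \gamma=\eta^2\Tr{H^2},\\
\sigma(B,B')=\alpha(B,B')+\gamma^{-1}\overline{\beta(B)}\beta(B').
\end{gather*}
Then $\sigma$ is an inner product on $\mbf{M}_N$, whose norm we denote by $\|\cdot\|_\sigma$. The number $\sigma(1,1)$ is the density parameter of \cite{MO}. Our assumptions concern sequences of deterministic matrices $A,D_1,\dots,D_m$ and numbers $t\in(0,1]$, indexed by $N$.

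\paragraph{A1:} The norms $\|A\|,\|D_1\|,\dots,\|D_m\|$ are bounded.
\paragraph{A2:} The equation $t\Tr{H}=1$ has a solution $\eta\geq N^{-\epsilon}$. (It is unique, and from now on $\eta$ takes this value.)
\paragraph{A3:} The Gram matrix of $1,D_1,\dots,D_m$ with respect to $\sigma$ converges to the Gram matrix of vectors $e,y_1,\dots,y_m$, where $e\neq0$ and $y_p-y_q\notin\C e$ for $p\neq q$.

\medskip
The first result is about Gauss-divisible matrices. It is stated at the origin, and any other point $z$ is reached by replacing $A$ with $A-z$.

\begin{theorem}\label{thm1}
For every $k$ there is an $\epsilon_k>0$ with the following property. Assume A1--A3 with $\epsilon=\epsilon_k$, and let $M=A+\sqrt{t}G$ with $G$ a Ginibre matrix. Then for every $\mbf{p}\in\{1,\dots,m\}^k$,
\begin{equation}\label{eq:thm1}
\lim_{N\to\infty}\rho^{\mbf{p}}_N(\zeta)=R_k(\xi;e),\qquad \xi_a=\zeta_ae-y_{p_a}.
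\end{equation}
The convergence is uniform on compact subsets of the set where the $\xi_a$ are distinct. It also holds after integration against any $f\in C_c(\C^k)$.
\end{theorem}

When all the $p_a$ are equal and $\|e\|=1$, we shall see that the limit is the Ginibre correlation function $\det[\pi^{-1}\exp(\bar\zeta_a\zeta_b-|\zeta_a|^2/2-|\zeta_b|^2/2)]$, as it must be by \cite{MO}. Removing the Gaussian component gives our main theorem.

\begin{theorem}\label{thm2}
Let $X=N^{-1/2}(\chi_{ij})$, where the $\chi_{ij}$ are independent copies of a random variable $\chi$ with $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$ and all moments finite. Fix $|z|<1$ and let $M=X-z$. Let $D_1,\dots,D_m$ be deterministic matrices of bounded norm such that
\[
\Tr{D_p}\to0,\qquad (1-|z|^2)\Tr{D_p^*D_q}\to(y_p,y_q),
\]
for distinct vectors $y_1,\dots,y_m$, and let $e$ be a unit vector orthogonal to them. Then for all $k$, $\mbf{p}$ and $f\in C_c(\C^k)$, the left side of \eqref{eq:rhodef} converges to $\int f(\zeta)R_k(\xi;e)\,d\zeta$, where $\xi_a=\zeta_ae-y_{p_a}$. Moreover, $(\mc{P}^N_1,\dots,\mc{P}^N_m)$ converges in distribution to the unique tuple of point processes $(\mc{P}_{y_1},\dots,\mc{P}_{y_m})$ with these correlation functions.
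\end{theorem}

The condition $\Tr{D_p}\to0$ is a normalisation, since a scalar perturbation only translates the spectrum. For the family $X+xN^{-1/2}D$ with $D$ traceless, the theorem says that $z$ and $D$ enter only through the rescaled parameter $x\sqrt{(1-|z|^2)\Tr{D^*D}}$. This is the non-Hermitian form of the universality found in \cite{SA}. Random perturbations independent of $X$ are covered by conditioning.

\begin{cor}\label{cor:BM}
Let $X$ and $z$ be as in Theorem \ref{thm2}. Let $W_\tau$ be independent of $X$, with entries that are independent complex Brownian motions of variance $\tau/N$. Then the processes
\[
\sum_{j}\delta_{\sqrt{N}(\lambda_j(X+W_{\tau/N})-z)},\qquad \tau\geq0,
\]
where $\lambda_j$ denotes the eigenvalues, converge in finite-dimensional distributions to $(\mc{P}_{y(\tau)})_{\tau\geq0}$, with $y(\tau)=\sqrt{1-|z|^2}\,1_{[0,\tau]}\in L^2(0,\infty)$. All joint correlation functions converge weakly, and the limit is stationary in $\tau$.
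\end{cor}

\begin{cor}\label{cor:two}
Let $w=|\zeta_1-\zeta_2|^2$ and $d=\|y_1-y_2\|^2$. The joint two-point function of $\mc{P}_{y_1}$ and $\mc{P}_{y_2}$ is
\begin{equation}\label{eq:two}
\frac{1}{\pi^2}\left[1+\frac{\partial^2}{\partial w^2}\left(\frac{w^2\,(1-e^{-w-d})}{(w+d)^2}\right)\right].
\end{equation}
\end{cor}

For Brownian motion $d=(1-|z|^2)|\tau_1-\tau_2|$. The function \eqref{eq:two} is the quantity studied for Ginibre matrices in \cite{FL}, and we claim no priority for its form. For $d\to\infty$ its connected part decays as $2/(\pi d)^2$. For $w$ and $d$ both small it behaves as $2d^2/(\pi^2(w+d)^3)$, which agrees with the heavy-tailed law of the overlap found in \cite{BD}.

We close this section with the limits of the results. We do not prove convergence in path space, and we do not treat real entries or the spectral edge. The exponent $\epsilon_k$ is not optimised, because any positive value suffices for Theorem \ref{thm2}. For the same reason, resolvents can be bounded by their norms throughout the proof of Theorem \ref{thm1}.

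\section{Preliminaries}
Until the end of Section \ref{sec:K} we assume A1--A3 and fix $k$ and $\mbf{p}$. We set
\[
\ell=N^{\kappa},\qquad \epsilon=\kappa/10,
\]
where $\kappa>0$ is small in terms of $k$. Thus $\eta^2\ell^2\geq\ell^{9/5}$ and $\eta^{-8}\leq\ell^{4/5}$. The point $\zeta$ ranges over a compact set, $N$ is large, and $c,C$ are positive constants. An exponent $C$, as in $\ell^C$ or $N^C$, depends only on $k$. We put
\[
B_a=\zeta_a-D_{p_a},\qquad A_a=A-N^{-1/2}B_a,\qquad M_a=M-N^{-1/2}B_a .
\]
Then $\zeta_a$ is a point of $\mc{P}^N_{p_a}$ exactly when $M_a$ is singular. By A1 and A3, $\|B_a\|$ and $\|B_a\|_\sigma$ are bounded, and in particular so is $|\beta(B_a)|^2/\gamma$.

From $t\Tr{H}=1$ and Cauchy--Schwarz we get
\begin{equation}\label{eq:trivial}
\eta^2\leq t\leq1,\qquad c\leq H,\wt{H}\leq\eta^{-2},\qquad \eta^2/t^2\leq\gamma\leq\eta^{-2}.
\end{equation}
Since $\beta(B)=\alpha(A,B)/\eta$ and $\alpha(A,A)\leq\eta^2/t$, we have $|\beta(B)|^2\leq\alpha(B,B)/t$. Hence
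\begin{equation}\label{eq:norms}
\alpha(B,B)\leq\|B\|_\sigma^2\leq2\eta^{-2}\alpha(B,B)\leq2\eta^{-4}\Tr{B^*B}.
\end{equation}

Bold capitals $\mbf{B},\mbf{C}$ denote $k\times k$ block matrices with blocks in $\mbf{M}_N$. On $\C^k\otimes\C^N$ we identify $s\in\mbf{M}_k$ with $s\otimes1$ and $A\in\mbf{M}_N$ with $1\otimes A$. We write $\beta(\mbf{B})$ for the $k\times k$ matrix $(\beta(\mbf{B}_{ij}))$. We write $\alpha(\mbf{B}',\mbf{B})=\sum_{ij}\alpha(\mbf{B}'_{ij},\mbf{B}_{ij})$, and likewise for $\sigma$. Finally,
\[
g(\mbf{B}):=-N^{-1/2}\tr(A^*H\mbf{B})-\frac{1}{2N}\tr\big((A^*H\mbf{B})^2\big).
\]
Both $g(\mbf{B})$ and $\tr\beta(\mbf{B})^2$ are invariant under conjugation of $\mbf{B}$ by $\mbf{U}_k$. If $\mbf{B}$ is block triangular, they depend only on its diagonal blocks. The next lemma will be used for both of our integrals.

\begin{lemma}\label{lem:expand}
Let $s_1,s_2\in\mbf{M}_k$ and $\mbf{B},\mbf{B}'$ have norms $O(\ell^k)$, and put $s_+=s_1+s_2$. Then
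\begin{multline*}
\det\begin{pmatrix}\eta+N^{-1/2}s_1&A-N^{-1/2}\mbf{B}\\-(A-N^{-1/2}\mbf{B}')^*&\eta+N^{-1/2}s_2\end{pmatrix}
=(\det H)^{-k}\exp\Big\{\frac{\eta\sqrt{N}}{t}\tr s_++\frac{1}{t}\tr s_1s_2\\
-\frac{\gamma}{2}\tr s_+^2+\tr s_+\big(\beta(\mbf{B})+\beta(\mbf{B}')^*\big)+\alpha(\mbf{B}',\mbf{B})+g(\mbf{B})+\overline{g(\mbf{B}')}+O(\ell^CN^{-1/2})\Big\}.
\end{multline*}
\end{lemma}
\begin{proof}
The matrix is $\mc{D}_0+N^{-1/2}(\Delta_1+\Delta_2)$, where $\Delta_1=\diag(s_1,s_2)$ and
\[
\mc{D}_0=\begin{pmatrix}\eta&A\\-A^*&\eta\end{pmatrix},\qquad
\mc{D}_0^{-1}=\begin{pmatrix}\eta H&-HA\\A^*H&\eta\wt{H}\end{pmatrix},\qquad
\Delta_2=\begin{pmatrix}0&-\mbf{B}\\\mbf{B}'^*&0\end{pmatrix}.
\]
We have $\det\mc{D}_0=(\det H)^{-k}$ and $\|\mc{D}_0^{-1}\|\leq1/\eta$. Expand the logarithm of the determinant to second order. The remainder is $O(N(\ell^k/\eta\sqrt{N})^3)$. The first-order term gives the term with $\tr s_+$ and the linear parts of $g(\mbf{B})$ and $\overline{g(\mbf{B}')}$. For the second-order term, $HA=A\wt{H}$ and $\Tr{HAA^*H}=1/t-\gamma$ give\begin{align*}
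N^{-1}\tr(\mc{D}_0^{-1}\Delta_1)^2&=\gamma\tr s_+^2-(2/t)\tr s_1s_2,\\
N^{-1}\tr(\mc{D}_0^{-1}\Delta_1\mc{D}_0^{-1}\Delta_2)&=-\tr s_+\big(\beta(\mbf{B})+\beta(\mbf{B}')^*\big),\\
N^{-1}\tr(\mc{D}_0^{-1}\Delta_2)^2&=N^{-1}\tr(A^*H\mbf{B})^2+N^{-1}\tr(HA\mbf{B}'^*)^2-2\alpha(\mbf{B}',\mbf{B}).\qedhere
\end{align*}
\end{proof}

Away from the saddle points we use the following bounds.

\begin{lemma}\label{lem:tails}
Let $\mbf{K}\geq c$ be Hermitian of size $kN$, let $W\in\mbf{M}_k$ be Hermitian, and put $w=\|W\|$. Then $|\det(1+i\mbf{K}W)|\geq(1+c^2w^2)^{N/2}$. If $\mbf{K}^{-1}+W>0$, then also
\[
\log\det(1+\mbf{K}W)\leq\tr\mbf{K}W-c'N\min(w,w^2).
\]
\end{lemma}
\begin{proof}
The Hermitian matrix $\mbf{K}^{1/2}W\mbf{K}^{1/2}$ has at least $N$ eigenvalues $\mu$ with $|\mu|\geq cw$. Now use $|1+i\mu|^2=1+\mu^2$, and $\mu-\log(1+\mu)\geq\frac14\min(|\mu|,\mu^2)$ for $\mu>-1$.
\end{proof}

For an upper triangular $T$ put $|T|_*=\max_{b<a}|T_{ba}|^{1/(a-b)}$. For $T\in\mbf{T}_k$ define the block matrix $\mbf{C}=\mbf{C}(T)$ by
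\begin{equation}\label{eq:C}
\mbf{C}_{jb}=\sum_aT_{ba}(T^{-1})_{aj}B_a .
\end{equation}
It is block lower triangular, with diagonal blocks $B_1,\dots,B_k$. For $\lambda>0$ let $T_\lambda$ have entries $\lambda^{a-b}T_{ba}$. Then
\begin{equation}\label{eq:scaling}
|T_\lambda|_*=\lambda|T|_*,\qquad \mbf{C}(T_\lambda)_{jb}=\lambda^{j-b}\mbf{C}(T)_{jb}.
\end{equation}
In particular $\|T\|$, $\|\mbf{C}\|$ and $\|\mbf{C}\|_\sigma$ are at most $C(1+|T|_*)^k$.

\begin{lemma}\label{lem:T}
We have $\|\mbf{C}\|_\sigma^2=\sum_{a,b}Q_{ab}(Q^{-1})_{ba}\sigma(B_a,B_b)$. If $\|B_a-B_b\|_\sigma\geq c$ for $a\neq b$, then $|T|_*\leq C(1+\|\mbf{C}\|_\sigma)$. The same holds for vectors $\xi_a$ in any Hilbert space. Consequently \eqref{eq:R} converges absolutely, and it is a continuous function of the Gram matrix of $e,\xi_1,\dots,\xi_k$ on the set where the $\xi_a$ are distinct.
\end{lemma}
\begin{proof}
The identity follows by expanding the square and using $Q^{-1}=T^{-1}(T^{-1})^*$. By \eqref{eq:C}, $\sum_jT_{ja}\mbf{C}_{jb}=T_{ba}B_a$, that is,
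\begin{equation}\label{eq:recursion}
T_{ba}(B_a-B_b)=\sum_{b<j\leq a}T_{ja}\mbf{C}_{jb}.
\end{equation}
Induction on $a-b$ gives $|T_{ba}|\leq C(1+\|\mbf{C}\|_\sigma)^{a-b}$. The integrand in \eqref{eq:R} is therefore at most $C(1+|T|_*)^Ce^{-c|T|_*^2}$, and dominated convergence applies.
\end{proof}

We give the Hermitian $k\times k$ matrices the Lebesgue measure of the Frobenius norm. For every $K\in\mbf{M}_k$,
\begin{equation}\label{eq:gauss}
\int e^{-2\gamma\tr s^2+2\tr sK}ds=\Big(\frac{\pi}{2\gamma}\Big)^{k^2/2}e^{\tr K^2/2\gamma}.
\end{equation}
Let $dV$ be the invariant probability measure on the Stiefel manifold $\mbf{U}_{N,k}$ of $N\times k$ isometries. In polar coordinates $Z=VP^{1/2}$, Lebesgue measure on $\C^{N\times k}$ is
\begin{equation}\label{eq:polar}
dZ=d_kv_{N,k}(\det P)^{N-k}dP\,dV,\qquad d_k=\frac{\pi^k}{2^{k(k-1)/2}},\qquad v_{N,k}=\prod_{a=1}^k\frac{\pi^{N-a}}{(N-a)!}.
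\end{equation}
This is the standard formula behind the complex Wishart density.

\section{Partial Schur Decomposition for Several Matrices}
Suppose that $M_a\mbf{v}_a=0$ for linearly independent vectors $\mbf{v}_1,\dots,\mbf{v}_k$. After rescaling them, Gram--Schmidt gives
\[
(\mbf{v}_1,\dots,\mbf{v}_k)=VT,\qquad V=(\mbf{u}_1,\dots,\mbf{u}_k)\in\mbf{U}_{N,k},\quad T\in\mbf{T}_k .
\]
In these variables the eigenvector equations read
\begin{equation}\label{eq:schur}
M\mbf{u}_j=N^{-1/2}\sum_{b\leq j}\mbf{C}_{jb}\mbf{u}_b,\qquad j=1,\dots,k .
\end{equation}
If the $D_{p_a}$ vanish, the blocks $\mbf{C}_{jb}$ are scalars and \eqref{eq:schur} is the usual partial Schur decomposition.

Regard $V$ as the vector $(\mbf{u}_1,\dots,\mbf{u}_k)\in\C^k\otimes\C^N$. For any block matrix $\mbf{C}$, put $\mc{L}=A-N^{-1/2}\mbf{C}$ and define a measure on $\mbf{U}_{N,k}$ by
\[
d\nu_{\mbf{C}}(V)=v_{N,k}\Big(\frac{N}{\pi t}\Big)^{Nk}e^{-\frac{N}{t}\|\mc{L}V\|_F^2}\,dV .
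\]
Let $V^\perp$ complete $V$ to a unitary matrix. For a $k\times k$ array $\Theta$ of elements of $\mbf{M}_N$, and with $\mbf{v}_b$ the columns of $VT$, define
\[
L_a=(\Theta_{a1}\mbf{v}_1,\dots,\Theta_{ak}\mbf{v}_k),\qquad
F(V,T,\Theta)=\E\prod_{a=1}^k\Big|\det\big(L_a,\,(A_a+\sqrt{t}G)V^\perp\big)\Big|^2 .
\]

\begin{prop}\label{prop:formula}
Let $\Theta_{ab}=B_b-B_a$ for $a\neq b$ and $\Theta_{aa}=1$. For large $N$,
\begin{equation}\label{eq:formula}
\rho_N^{\mbf{p}}(\zeta)=N^{-k^2}\int_{\mbf{T}_k}\int_{\mbf{U}_{N,k}}F(V,T,\Theta)\,d\nu_{\mbf{C}(T)}(V)\,dT .
\end{equation}
\end{prop}
\begin{proof}
Almost surely all eigenvalues are simple, so each determines its eigenvector up to a scalar. We first count only those $k$-tuples whose eigenvectors are linearly independent.

Let $\mc{I}$ be the set of $(\zeta,[\mbf{v}_1],\dots,[\mbf{v}_k],M)$ such that the $\mbf{v}_a$ are independent and $M_a\mbf{v}_a=0$. These equations fix $MV$ and leave $MV^\perp$ free. Hence $\mc{I}$ is a complex manifold of dimension $k+k(N-1)+N(N-k)=N^2$. We apply the area formula \cite[Section 3.2]{Federer} to the projection of $\mc{I}$ onto $M$.

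Fix a point of $\mc{I}$. As local coordinates we use $\zeta$, the matrix $MV^\perp$ with $V^\perp$ frozen, and affine coordinates for each $[\mbf{v}_a]$. The latter are taken along $N-1$ vectors that form, together with $\mbf{v}_a$, a matrix whose determinant has modulus one. Differentiating $M_a\mbf{v}_a=0$ gives
\[
(dM)\mbf{v}_a=N^{-1/2}\mbf{v}_a\,d\zeta_a-M_a\,d\mbf{v}_a .
\]
Since $|\det(VT,V^\perp)|=1$, the Jacobian is the product over $a$ of the squared moduli of the determinants of these $k$ linear maps. It does not depend on the choice of the $N-1$ vectors, and we choose the $\mbf{v}_b$ with $b\neq a$ and the columns of $V^\perp$. As $M_a\mbf{v}_b=N^{-1/2}(B_b-B_a)\mbf{v}_b$, the Jacobian is
\[
N^{-k^2}\prod_{a=1}^k|\det(L_a,M_aV^\perp)|^2 .
\]

To identify the volume element of $[\mbf{v}_a]$, choose instead the vectors $\mbf{u}_1,\dots,\mbf{u}_{a-1}$ and an orthonormal basis of $\{\mbf{u}_1,\dots,\mbf{u}_a\}^\perp$. For fixed $\mbf{v}_1,\dots,\mbf{v}_{a-1}$, the volume element is then $\prod_{b<a}dT_{ba}$ times the Fubini--Study measure of $[\mbf{u}_a]$, which has total mass $\pi^{N-a}/(N-a)!$. The phases of the $\mbf{u}_a$ can be absorbed into $T$, so these measures combine to give $v_{N,k}\,dV\,dT$. Finally, by \eqref{eq:schur} the density of $M$ equals $(N/\pi t)^{Nk}\exp(-\frac{N}{t}\|\mc{L}V\|_F^2)$ times the Gaussian density of $MV^\perp$. Integrating over $MV^\perp$ gives the right side of \eqref{eq:formula}.

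It remains to show that dependent tuples almost surely do not occur. For $p\neq q$ and every $x\in\C$, the matrix $D_p-D_q-x$ has rank greater than $k$. For large $|x|$ it is invertible. For bounded $x$ its $\sigma$-norm is at least $c$ by A3, so its rank is at least $c\eta^4N$ by \eqref{eq:norms}.

Now suppose that $\mbf{v}_1,\dots,\mbf{v}_j$ are independent and $\mbf{v}_{j+1}=\sum_{a\leq j}x_a\mbf{v}_a$, where $j<k$. Then
\[
\sum_{a\leq j}x_a(B_a-B_{j+1})\mbf{v}_a=0 .
\]
Each $B_a-B_{j+1}$ has rank greater than $k$; if $p_a=p_{j+1}$ it is a non-zero scalar. Fix $\zeta_1,\dots,\zeta_j$. For given $\zeta_{j+1}$ and $[x_1:\dots:x_j]$, the displayed equation confines $(\mbf{v}_1,\dots,\mbf{v}_j)$ to a subspace of codimension greater than $k$. The union over these $j$ complex parameters is a null set. By the first part of the proof, applied to $j$ points, the expected number of independent $j$-tuples in a null set is zero.
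\end{proof}

When only one matrix is involved we recover a formula of the type in \cite{MO}. It is the form we need near coinciding points.

\begin{cor}\label{cor:single}
Let $p_1=\dots=p_k$ and $\Delta(\zeta)=\prod_{b<a}(\zeta_a-\zeta_b)$. For strictly upper triangular $S\in\mbf{M}_k$, let $\mbf{C}[S]$ be block lower triangular with diagonal blocks $B_a$ and $\mbf{C}[S]_{jb}=S_{bj}1$ for $j>b$. Let $\Theta^0_{ab}=1$ for all $a,b$. Then
\[
\rho_N^{\mbf{p}}(\zeta)=N^{-k^2}|\Delta(\zeta)|^2\iint F(V,1,\Theta^0)\,d\nu_{\mbf{C}[S]}(V)\,dS .
\]
\end{cor}
\begin{proof}
The $\Theta_{ab}$ are scalars and $\det T=1$, so $F(V,T,\Theta)=|\Delta(\zeta)|^4F(V,1,\Theta^0)$. We have $\mbf{C}(T)=\mbf{C}[S]$, where $S$ is the strictly upper triangular part of $T\diag(\zeta)T^{-1}$. By \eqref{eq:recursion}, $T\mapsto S$ is a triangular bijection with $dS=|\Delta(\zeta)|^2dT$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
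The function $F$ and the measure $\nu_{\mbf{C}}$ carry reciprocal exponential factors. With $\mbf{B}=\diag(B_1,\dots,B_k)$, define
\[
\Psi:=(\det H)^{-k}\exp\Big\{-\frac{Nk\eta^2}{t}+2\Re g(\mbf{B})+\frac{1}{\gamma}\Re\tr\beta(\mbf{B})^2\Big\}.
\]
Their polynomial prefactors are
\[
f_N=d_kv_{k,k}\Big(\frac{2Nt^2\gamma}{\pi\eta^2}\Big)^{k^2/2},\qquad h_N=\frac{1}{d_k}\Big(\frac{N\eta^2}{2\pi t^2\gamma}\Big)^{k^2/2}.
\]
Both lie between $N^{-C}$ and $N^C$, and $N^{-k^2}f_Nh_N=c_k$.

Let $\Theta$ be any array with $\|\Theta_{ab}\|$ and $\|\Theta_{ab}\|_\sigma$ bounded, and put
\[
I(T,\Theta)=\int_{\mbf{U}_k}\exp\Big\{\sum_{a,b}|U_{ab}|^2\sigma(B_a,B_b)\Big\}\frac{\det[U_{aa'}Q_{bb'}\sigma(\Theta_{ab},\Theta_{a'b'})]}{(\det U)^k}\,dU .
\]
We call $V\in\mbf{U}_{N,k}$ \emph{typical} if
\begin{equation}\label{eq:typical}
\|V^*KV-t\Tr{K\wt{H}}1_k\|\leq N^{-1/4}
\end{equation}
for each of the matrices $K=\wt{H}$, $A^*H\Theta_{ab}$ and $\Theta_{ab}^*H\Theta_{a'b'}$. The following two lemmas are proved in Sections \ref{sec:F} and \ref{sec:K}. They hold uniformly for $\zeta$ in compact sets, with no separation required between the points.

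\begin{lemma}\label{lem:F}
For all $V$ and $T$ we have $F(V,T,\Theta)\leq e^{\ell}\|T\|^C\Psi$. If $V$ is typical and $|T|_*\leq\ell$, then
\[
F(V,T,\Theta)=f_N\Psi\big[I(T,\Theta)+O(\ell^CN^{-1/4})\big].
\]
\end{lemma}

\begin{lemma}\label{lem:K}
Let $\mbf{C}$ be block lower triangular with diagonal blocks $B_1,\dots,B_k$, and put
\[
E(\mbf{C})=\log\det(\eta^2+\mc{L}^*\mc{L})-Nk\eta^2/t-\log\Psi .
\]
Then
\begin{equation}\label{eq:Kcrude}
\nu_{\mbf{C}}(\mbf{U}_{N,k})\leq(N+\|\mbf{C}\|)^C\,\Psi^{-1}e^{-E(\mbf{C})} .
\end{equation}
If $\|\mbf{C}\|=O(\ell^k)$, then also
\begin{align}
E(\mbf{C})&=\alpha(\mbf{C},\mbf{C})+O(1),\label{eq:E}\\
\nu_{\mbf{C}}(\mbf{U}_{N,k})&=h_N\Psi^{-1}\big[e^{-\|\mbf{C}\|_\sigma^2}+O(N^{-1/4})\big],\label{eq:Kasymp}\\
\nu_{\mbf{C}}(V\text{ is not typical})&\leq\Psi^{-1}e^{-N^{1/4}}.\label{eq:Kconc}
\end{align}
\end{lemma}

We now deduce the theorem. Let $\zeta$ lie in a compact set on which the $\xi_a$ are distinct. By A3, $\|B_a-B_b\|_\sigma\geq c$ for $a\neq b$. We split the integral \eqref{eq:formula} at $|T|_*=\ell$.

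For $|T|_*\leq\ell$, the two lemmas give
\[
N^{-k^2}\int F\,d\nu_{\mbf{C}(T)}=c_ke^{-\|\mbf{C}(T)\|_\sigma^2}I(T,\Theta)+O(\ell^CN^{-1/4}).
\]
Here the $V$ that are not typical contribute at most $\ell^Ce^{\ell-N^{1/4}}$. The region has volume $O(\ell^C)$, so the integrated error tends to zero when $\kappa$ is small. By Lemma \ref{lem:T}, the main term integrates to $R_k(B_1,\dots,B_k;1)+o(1)$, where $R_k$ is computed in the Hilbert space $(\mbf{M}_N,\sigma)$. By A3 and continuity this converges uniformly to $R_k(\xi;e)$.

For $r=|T|_*>\ell$ we use convexity. By \eqref{eq:scaling}, replacing $T$ with $T_\lambda$ conjugates $\mc{L}$ by $\diag(\lambda,\lambda^2,\dots,\lambda^k)$. This multiplies each minor of $\mc{L}$ by a power of $\lambda$. By Cauchy--Binet, $\det(\eta^2+\mc{L}^*\mc{L})$ is a positive linear combination of the squared moduli of these minors. Therefore
\[
E_T(x):=E\big(\mbf{C}(T_{e^x/r})\big)
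\]
is a convex function of $x$. From \eqref{eq:E} we have $E_T(0)=O(1)$. From \eqref{eq:E}, \eqref{eq:norms} and Lemma \ref{lem:T} we have $E_T(\log\ell)\geq c\eta^2\ell^2\geq c\ell^{9/5}$. Convexity then gives
\[
E(\mbf{C}(T))=E_T(\log r)\geq c\ell^{9/5}\frac{\log r}{\log\ell}.
\]
Combining this with \eqref{eq:Kcrude} and the first bound of Lemma \ref{lem:F},
\[
\int F\,d\nu_{\mbf{C}(T)}\leq e^{\ell}(Nr)^C\exp\Big\{-c\ell^{9/5}\frac{\log r}{\log\ell}\Big\}.
\]
The set $\{|T|_*\leq r\}$ has volume $O(r^C)$, so the region $|T|_*>\ell$ contributes $O(e^{-\ell})$. This proves the uniform convergence in \eqref{eq:thm1}.

Next let $p_1=\dots=p_k$. We repeat the argument for the formula of Corollary \ref{cor:single}, with $S$ in place of $T$. The scaling \eqref{eq:scaling} is unchanged. The bound $|S|_*\leq C(1+\|\mbf{C}[S]\|_\sigma)$ now follows from $\sigma(1,1)\geq c$ and needs no separation of the points. So, uniformly on all compact subsets of $\C^k$,
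\begin{align}
\rho_N^{\mbf{p}}(\zeta)&\to c_k\|e\|^{2k^2}|\Delta(\zeta)|^2\iint\exp\Big\{\|e\|^2\Big(\sum_{a,b}|U_{ab}|^2\bar\zeta_a\zeta_b-\sum_a|\zeta_a|^2-\|S\|_F^2\Big)\Big\}\,dU\,dS\nonumber\\
&=\det\Big[\frac{\|e\|^2}{\pi}\exp\big\{\|e\|^2(\bar\zeta_a\zeta_b-\tfrac12|\zeta_a|^2-\tfrac12|\zeta_b|^2)\big\}\Big].\label{eq:ginibre}
\end{align}
The last step is the Harish-Chandra--Itzykson--Zuber formula.

Finally, let $\mbf{p}$ be arbitrary and $f\in C_c(\C^k)$. Choose $\epsilon_k$ so that the above holds for all orders up to $2k$. Take a disc whose $k$-th Cartesian power contains the support of $f$, and let $\mc{N}$ be the total number of points of $\mc{P}_1^N,\dots,\mc{P}^N_m$ in it. By \eqref{eq:ginibre}, $\E\mc{N}^{2k}=O(1)$. Also by \eqref{eq:ginibre}, the probability that some $\mc{P}_p^N$ has two points in the disc within distance $\delta$ is $O(\delta^2)$. By Cauchy--Schwarz, tuples that contain such a pair contribute $O(\delta)$ to \eqref{eq:rhodef}. On the remaining set the convergence is uniform. Letting $N\to\infty$ and then $\delta\to0$ shows that the limit is locally integrable and completes the proof. \qed

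\section{Expectation of Characteristic Polynomials}\label{sec:F}
In this section we prove Lemma \ref{lem:F}. We begin with a dual formula in which $N$ is only a parameter. Put $\mbf{A}=\diag(A_1,\dots,A_k)$. For $Y\in\mbf{M}_k$ let
\[
\mc{D}(Y)=\begin{pmatrix}Y&\mbf{A}\\-\mbf{A}^*&Y^*\end{pmatrix},\qquad
\mc{J}=\begin{pmatrix}\diag(L_1,\dots,L_k)&0\\0&1_k\otimes V\end{pmatrix}.
\]
These have sizes $2kN\times2kN$ and $2kN\times2k^2$.

\begin{lemma}\label{lem:dual}
We have
\begin{equation}\label{eq:dual}
F=\Big(\frac{N}{\pi t}\Big)^{k^2}\int_{\mbf{M}_k}e^{-\frac{N}{t}\tr YY^*}\det\begin{pmatrix}\mc{D}(Y)&\mc{J}\\-\mc{J}^*&0\end{pmatrix}dY .
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi=1-VV^*$, $\hat{A}_a=L_aV^*+A_a\Pi$ and $K_a=\hat{A}_a+\sqrt{t}G\Pi$. Then $F=\E\prod_a|\det K_a|^2$. In terms of anticommuting vectors $\varphi_a,\bar\varphi_a,\psi_a,\bar\psi_a$,
\[
\prod_a|\det K_a|^2=\prod_a\det\begin{pmatrix}0&K_a\\-K_a^*&0\end{pmatrix}=\int\exp\sum_a\big(\bar\varphi_aK_a\psi_a-\bar\psi_aK_a^*\varphi_a\big).
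\]
The average over $G$ replaces $K_a$ by $\hat{A}_a$ and produces the factor
\[
\exp\Big\{\frac{t}{N}\sum_{a,b}(\bar\varphi_a\varphi_b)(\bar\psi_b\Pi\psi_a)\Big\}
=\E_Y\exp\sum_{a,b}\big(Y_{ab}\,\bar\varphi_a\varphi_b+\overline{Y_{ab}}\,\bar\psi_b\Pi\psi_a\big),
\]
where $Y$ has i.i.d.\ complex Gaussian entries of variance $t/N$. The Berezin integral now gives
\[
F=\E_Y\det\begin{pmatrix}Y\otimes1&\diag(\hat{A}_a)\\-\diag(\hat{A}_a)^*&Y^*\otimes\Pi\end{pmatrix}.
\]
This determinant equals the one in \eqref{eq:dual}. To see it, write the second block in the basis $(V,V^\perp)$. Expanding the determinant in \eqref{eq:dual} along its last $k^2$ rows and columns deletes the rows and columns of $\mc{D}(Y)$ that belong to $V$. What remains is the matrix above, up to a simultaneous permutation of rows and columns.
\end{proof}

Next we bound the integrand for all $Y$.

\begin{lemma}\label{lem:global}
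Let $w=\|YY^*+N^{-2}-\eta^2\|$. The integrand in \eqref{eq:dual} has modulus at most
\[
N^C\|T\|^C\,\Psi\exp\{C\eta^{-8}-cN\min(w,w^2)\}.
\]
\end{lemma}
\begin{proof}
The bordered determinant is $\det(\mc{J}^*\mc{J})$ times the determinant of the compression of $\mc{D}=\mc{D}(Y)$ to the orthogonal complement of the range of $\mc{J}$. Its modulus is therefore at most $\|\mc{J}\|^{4k^2}$ times the product of all but the $2k^2$ smallest singular values of $\mc{D}$. That product is at most $N^{2k^2}\det(N^{-2}+\mc{D}\mc{D}^*)^{1/2}$, and $\|\mc{J}\|\leq C\|T\|$. Fischer's inequality bounds the determinant of a positive block matrix by the product of the determinants of its diagonal blocks. It gives
\[
\det(N^{-2}+\mc{D}\mc{D}^*)\leq\det(N^{-2}+YY^*+\mbf{A}\mbf{A}^*)\,\det(N^{-2}+Y^*Y+\mbf{A}^*\mbf{A}).
\]

Apply Lemma \ref{lem:tails} with $\mbf{K}=(\eta^2+\mbf{A}\mbf{A}^*)^{-1}$ and $W=YY^*+N^{-2}-\eta^2$. The resolvent identity gives $\|\mbf{K}-H\|\leq C\eta^{-4}N^{-1/2}$, so
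\[
\tr\mbf{K}W=\frac{N}{t}\tr W+O(\sqrt{N}\eta^{-4}w).
\]
For any fixed $\delta>0$, the error term is at most $\delta N\min(w,w^2)+C_\delta\eta^{-8}$. Hence
\[
e^{-\frac{N}{t}\tr YY^*}\det(N^{-2}+YY^*+\mbf{A}\mbf{A}^*)\leq e^{-Nk\eta^2/t}\det(\eta^2+\mbf{A}\mbf{A}^*)\,e^{C\eta^{-8}-cN\min(w,w^2)} .
\]
By Lemma \ref{lem:expand} with $s_1=s_2=0$ and $\mbf{B}'=\mbf{B}$, we have $e^{-Nk\eta^2/t}\det(\eta^2+\mbf{A}\mbf{A}^*)\leq C\Psi$. The second determinant obeys the same bound, and we take the geometric mean.
\end{proof}

Since $\eta^{-8}\leq\ell^{4/5}$, integrating this bound proves the first claim of Lemma \ref{lem:F}.

For the second claim let $V$ be typical and $|T|_*\leq\ell$. Write $Y=RU^*$ in polar form, with $R=\eta+N^{-1/2}s\geq0$ and $U\in\mbf{U}_k$. If $\|s\|>\ell$, then $Nw^2\geq c\eta^2\ell^2$. By Lemma \ref{lem:global}, this region contributes $O(e^{-\ell}f_N\Psi)$. For $\|s\|\leq\ell$, formula \eqref{eq:polar} for $k\times k$ matrices, with $P=R^2$, gives
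\[
dY=d_kv_{k,k}\Big(\frac{2\eta}{\sqrt{N}}\Big)^{k^2}\big(1+O(\ell^CN^{-1/2})\big)\,ds\,dU .
\]
In this region $\mc{D}$ is invertible, and the bordered determinant is $\det\mc{D}\cdot\det(\mc{J}^*\mc{D}^{-1}\mc{J})$. We treat the two factors in turn, using
\begin{equation}\label{eq:factor}
\mc{D}=\begin{pmatrix}1&0\\0&U\end{pmatrix}\begin{pmatrix}R&\mbf{A}\\-(U^*\mbf{A}U)^*&R\end{pmatrix}\begin{pmatrix}U^*&0\\0&1\end{pmatrix}.
\end{equation}

Apply Lemma \ref{lem:expand} with $s_1=s_2=s$ and $\mbf{B}'=U^*\mbf{B}U$. Its two terms with a factor $1/t$ cancel against the Gaussian weight, and we get
\begin{multline*}
e^{-\frac{N}{t}\tr R^2}\det\mc{D}=\Psi\exp\Big\{-2\gamma\tr s^2+2\tr s\big(\beta(\mbf{B})+\beta(\mbf{B}')^*\big)\\
-\frac1\gamma\Re\tr\beta(\mbf{B})^2+\alpha(\mbf{B}',\mbf{B})+O(\ell^CN^{-1/2})\Big\}.
\end{multline*}
Without the error term, the integral of the exponential over all Hermitian $s$ is, by \eqref{eq:gauss},
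\begin{equation}\label{eq:sint}
\Big(\frac{\pi}{2\gamma}\Big)^{k^2/2}e^{\sigma(\mbf{B}',\mbf{B})},\qquad \sigma(\mbf{B}',\mbf{B})=\sum_{a,b}|U_{ab}|^2\sigma(B_a,B_b).
\end{equation}
The integral of its modulus is $O(\gamma^{-k^2/2})$, because the $\|B_a\|_\sigma$ are bounded. The part with $\|s\|>\ell$ is smaller by a factor $O(e^{-\ell})$, because $\gamma\ell^2\geq\ell^{9/5}$. Errors that are uniform in $s$ can therefore be taken outside the integral.

For the second factor, \eqref{eq:factor} gives
\[
\mc{D}^{-1}=\begin{pmatrix}U\otimes\eta H&-HA\\A^*H&U^*\otimes\eta\wt{H}\end{pmatrix}+O(\ell^CN^{-1/2}).
\]
Since $V$ is typical,
\[
\mc{J}^*\mc{D}^{-1}\mc{J}=\frac{t}{\eta}\begin{pmatrix}[U_{aa'}Q_{bb'}\alpha(\Theta_{ab},\Theta_{a'b'})]&-\Gamma^*\\\Gamma&\gamma\,U^*\otimes1_k\end{pmatrix}+O(\ell^CN^{-1/4}),
\]
where $\Gamma_{(a,j),(a',b)}=\delta_{aa'}T_{jb}\beta(\Theta_{ab})$. Taking the Schur complement adds $\gamma^{-1}\Gamma^*(U\otimes1_k)\Gamma$ to the upper left block, which replaces $\alpha$ by $\sigma$. All entries are $O(\ell^C)$, and $t^2\gamma/\eta^2\geq1$ by \eqref{eq:trivial}. Hence
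\[
\det(\mc{J}^*\mc{D}^{-1}\mc{J})=\Big(\frac{t^2\gamma}{\eta^2}\Big)^{k^2}\left[\frac{\det[U_{aa'}Q_{bb'}\sigma(\Theta_{ab},\Theta_{a'b'})]}{(\det U)^k}+O(\ell^CN^{-1/4})\right].
\]
The main term does not depend on $s$. We multiply by \eqref{eq:sint} and integrate over $U$. The constants combine to
\[
d_kv_{k,k}\left(\frac{N}{\pi t}\cdot\frac{2\eta}{\sqrt{N}}\cdot\sqrt{\frac{\pi}{2\gamma}}\cdot\frac{t^2\gamma}{\eta^2}\right)^{k^2}=f_N ,
\]
and Lemma \ref{lem:F} follows. \qed

\section{Integral over the Stiefel Manifold}\label{sec:K}
In this section we prove Lemma \ref{lem:K}. We compare $\nu_{\mbf{C}}$ with the Gaussian measure
\[
d\mu(Z)=\Big(\frac{N}{\pi t}\Big)^{Nk}e^{-\frac{N}{t}(\eta^2\|Z\|_F^2+\|\mc{L}Z\|_F^2)}dZ
\]
on $\C^{N\times k}$, which has total mass $\det(\eta^2+\mc{L}^*\mc{L})^{-1}$. Let $\hat\mu$ be the corresponding probability measure.

\begin{lemma}\label{lem:shell}
Let $\delta=N^{-2}(1+\|\mc{L}\|)^{-2}$. For every measurable $\mc{A}\subset\mbf{U}_{N,k}$,
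\[
\nu_{\mbf{C}}(\mc{A})\leq C\delta^{-k^2}\Psi^{-1}e^{-E(\mbf{C})}\,\hat\mu\{VP^{1/2}:V\in\mc{A},\ \|P-1\|\leq\delta\}.
\]
\end{lemma}
\begin{proof}
For $\|P-1\|\leq\delta$ we have $(\det P)^{N-k}\geq c$, and the density of $\mu$ at $VP^{1/2}$ is within a constant factor of its value at $V$. By \eqref{eq:polar}, the set in braces has $\mu$-measure at least $c\delta^{k^2}e^{-Nk\eta^2/t}\nu_{\mbf{C}}(\mc{A})$. Now use the definition of $E(\mbf{C})$.
\end{proof}

Taking $\mc{A}=\mbf{U}_{N,k}$ gives \eqref{eq:Kcrude}. From now on $\|\mbf{C}\|=O(\ell^k)$, so $\|\mc{L}\|\leq C$.

Let $s$ be Hermitian with $\|s\|\leq\ell$, and put $W=2\eta s/\sqrt{N}$. We have
\[
\det(\eta^2+iW+\mc{L}^*\mc{L})=\det\begin{pmatrix}\eta&\mc{L}\\-\mc{L}^*&\eta+2is/\sqrt{N}\end{pmatrix}.
\]
Apply Lemma \ref{lem:expand} with $s_1=0$, $s_2=2is$ and both block matrices equal to $\mbf{C}$. Since $\mbf{C}$ is triangular, $g(\mbf{C})=g(\mbf{B})$ and $\tr\beta(\mbf{C})^2=\tr\beta(\mbf{B})^2$. We obtain
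\begin{multline}\label{eq:bosonic}
\frac{e^{\frac{N}{t}\tr(\eta^2+iW)}}{\det(\eta^2+iW+\mc{L}^*\mc{L})}=\Psi^{-1}\exp\Big\{-2\gamma\tr s^2-2i\tr s\big(\beta(\mbf{C})+\beta(\mbf{C})^*\big)\\
+\frac1\gamma\Re\tr\beta(\mbf{B})^2-\alpha(\mbf{C},\mbf{C})+O(\ell^CN^{-1/2})\Big\},
\end{multline}
where the trace on the left is over $\C^k$. At $s=0$ this is \eqref{eq:E}.

By \eqref{eq:polar}, the image of $\mu$ under $Z\mapsto Z^*Z$ has a density that is continuous at $1_k$, with value $d_ke^{-Nk\eta^2/t}\nu_{\mbf{C}}(\mbf{U}_{N,k})$ there. Its Fourier transform is a Gaussian integral, and it is integrable by Lemma \ref{lem:tails}. Fourier inversion gives
\[
\nu_{\mbf{C}}(\mbf{U}_{N,k})=\frac{1}{d_k}\Big(\frac{N}{2\pi t}\Big)^{k^2}\int\frac{e^{\frac{N}{t}\tr(\eta^2+iW)}}{\det(\eta^2+iW+\mc{L}^*\mc{L})}\,dW ,
\]
where $W$ runs over the Hermitian $k\times k$ matrices.

By Lemma \ref{lem:tails} and \eqref{eq:E}, the integrand has modulus at most $C\Psi^{-1}(1+c\|W\|^2)^{-N/2}$. The region $\|s\|>\ell$ therefore contributes $O(e^{-\ell}h_N\Psi^{-1})$. For $\|s\|\leq\ell$ we use \eqref{eq:bosonic}. The term linear in $s$ is purely imaginary, so the exponential has modulus at most $Ce^{-2\gamma\tr s^2}$, uniformly in $\mbf{C}$. We may thus drop the error term and extend the integral to all $s$, at a total cost of $O(\ell^CN^{-1/2}h_N\Psi^{-1})$. By \eqref{eq:gauss} with $K=-i(\beta(\mbf{C})+\beta(\mbf{C})^*)$, the result is
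\[
\frac{1}{d_k}\left(\frac{N}{2\pi t}\cdot\frac{2\eta}{\sqrt{N}}\cdot\sqrt{\frac{\pi}{2\gamma}}\right)^{k^2}\Psi^{-1}\exp\Big\{-\alpha(\mbf{C},\mbf{C})-\frac1\gamma\|\beta(\mbf{C})\|_F^2\Big\}=h_N\Psi^{-1}e^{-\|\mbf{C}\|_\sigma^2}.
\]
This proves \eqref{eq:Kasymp}.

It remains to prove \eqref{eq:Kconc}. Under $\hat\mu$, the vector $Z$ is a centred complex Gaussian with covariance
\[
\frac{t}{N}(\eta^2+\mc{L}^*\mc{L})^{-1}=\frac{t}{N}\big(1_k\otimes\wt{H}+O(\ell^CN^{-1/2})\big).
\]
Each $K$ in \eqref{eq:typical} has norm $O(\eta^{-2})$, so $Z^*KZ$ has mean $t\Tr{K\wt{H}}1_k+O(\ell^CN^{-1/2})$. Each entry of $Z^*KZ$ is a quadratic form in $kN$ standard Gaussians, whose matrix has norm $O(\eta^{-4}/N)$. Bernstein's inequality, applied to the real and imaginary parts, gives
\[
\hat\mu\big\{\|Z^*KZ-t\Tr{K\wt{H}}1_k\|>\tfrac12N^{-1/4}\big\}\leq Ce^{-c\eta^8\sqrt{N}} .
\]
If $V$ violates \eqref{eq:typical} and $\|P-1\|\leq\delta$, then $Z=VP^{1/2}$ lies in this event. Lemma \ref{lem:shell} and \eqref{eq:E} now give \eqref{eq:Kconc}. \qed

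\section{Proof of Theorem \ref{thm2}}
An event holds with overwhelming probability if its complement has probability $O(N^{-D})$ for every $D$. We write $x\prec y$ if, for every $\delta>0$, $|x|\leq N^\delta y$ with overwhelming probability.

We first recall the results that we quote. Let $X$ be as in Theorem \ref{thm2}. The law of $\chi$ may now depend on $N$, provided that each moment is bounded uniformly. It is standard that $\|X\|\leq C$ with overwhelming probability. Let $\Lambda$ be deterministic with $\|\Lambda+z\|\to0$. For $\eta>0$ put
\[
\mc{G}=\begin{pmatrix}-i\eta&X+\Lambda\\(X+\Lambda)^*&-i\eta\end{pmatrix}^{-1},\qquad
\mc{M}=\begin{pmatrix}-i(\eta+\mathsf{m})&\Lambda\\\Lambda^*&-i(\eta+\mathsf{m})\end{pmatrix}^{-1},
\]
where $\mathsf{m}>0$ solves $\mathsf{m}=(\eta+\mathsf{m})\Tr{((\eta+\mathsf{m})^2+\Lambda\Lambda^*)^{-1}}$. As $N\to\infty$ and $\eta\to0$ we have $\mathsf{m}^2\to1-|z|^2$. So the origin is in the bulk of the Hermitisation, and $\|\mc{M}\|\leq C$.

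\begin{prop}[Local laws]\label{prop:LL}
Fix $\delta>0$ and let $N^{-1+\delta}\leq\eta\leq N^{-\delta}$.
\begin{enumerate}
\item[(i)] \textup{\cite[Theorem 2.6]{CEHS}} The entries of $\mc{G}-\mc{M}$ are $\prec(N\eta)^{-1/2}$.
\item[(ii)] \textup{(\cite{CESmeso}, as quoted in \cite[Section 8]{MO})} If $\Lambda$ is a scalar and $\mc{B},\mc{B}'\in\mbf{M}_{2N}$ are deterministic and bounded, then
\[
N^{-1}\tr\big((\mc{G}\mc{B}\mc{G}-\mc{M}_{\mc{B}})\mc{B}'\big)\prec(N\eta^2)^{-1}.
\]
Here $\mc{M}_{\mc{B}}$ is the solution of $\mc{M}_{\mc{B}}=\mc{M}(\mc{B}+\mc{S}[\mc{M}_{\mc{B}}])\mc{M}$, where $\mc{S}[\mc{K}]=\diag(\Tr{\mc{K}_{22}},\Tr{\mc{K}_{11}})$.
\end{enumerate}
\end{prop}

The resolvent is Lipschitz with a polynomial constant, so by a net argument these bounds hold simultaneously for all $\eta$ and for bounded scalar shifts of $\sqrt{N}\Lambda$. Let $\Gamma(\eta)$ be the largest modulus of an entry of $\mc{G}$. The Ward identity gives $|\partial_\eta\mc{G}_{uv}|\leq\Gamma/\eta$, so $\eta\Gamma(\eta)$ is non-decreasing. Part (i) therefore implies
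\begin{equation}\label{eq:entries}
\Gamma(N^{-1-\omega})\prec N^{\omega}\qquad\text{for fixed }\omega\geq0 .
\end{equation}

\begin{prop}[Least singular value]\label{prop:smin}
Let $s_{\min}$ be the least singular value of $X+\Lambda$.
\begin{enumerate}
\item[(i)] \textup{\cite[Theorem 4.1]{PZ}} For $x\geq N^{-1/4}$ we have $\mathbb{P}(s_{\min}\leq x/N)\leq Cx$.
\item[(ii)] \textup{\cite[Theorem 2.1]{TV08}} If the law of $\chi$ is fixed, then for every $D$ there is a $D'$ such that $\mathbb{P}(s_{\min}\leq N^{-D'})=O(N^{-D})$.
\item[(iii)] \textup{\cite[Lemma 3.3]{BKMS}} If $X$ has an independent additive component $\sqrt{t}G$, then $\mathbb{P}(s_{\min}\leq x)\leq N^2x^2/t$.
\end{enumerate}
\end{prop}

Fix $k$ and $\mbf{p}$. We may assume that the $\epsilon_k$ decrease with $k$, and we take $t=N^{-\epsilon}$ with $\epsilon=\epsilon_{2k}/2$. As in \cite{EYY}, we construct a Gauss-divisible variable that matches three moments of $\chi$ and nearly matches the fourth. Let $\vartheta$ equal $(1-t)^{-3/2}$ with probability $(1-t)^3$ and $0$ otherwise. Let $\mathsf{g}$ be a standard complex Gaussian, with $\vartheta,\chi,\mathsf{g}$ independent. Put
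\[
\chi'=\sqrt{1-t}\,\vartheta\chi+\sqrt{t}\,\mathsf{g}.
\]
We have $\E\vartheta^2=1$, $\E\vartheta^3=(1-t)^{-3/2}$ and $\E\vartheta^4=1+O(t)$. Hence the mixed moments of $\chi'$ and $\chi$ agree up to order three and differ by $O(t)$ at order four. Let $X'=\sqrt{1-t}\,\wt{X}+\sqrt{t}G$ be the matrix built from $\chi'$, where $\wt{X}$ is built from $\vartheta\chi$.

\begin{lemma}\label{lem:verify}
For $M=X'-z$, the convergence of \eqref{eq:rhodef} stated in Theorem \ref{thm2} holds for all orders up to $2k$.
\end{lemma}
\begin{proof}
We check A1--A3 for $A=\sqrt{1-t}\,(\wt{X}+\Lambda)$, where $\Lambda=-z/\sqrt{1-t}$. The prefactor $\sqrt{1-t}$ rescales $\eta,\alpha,\beta,\gamma$ by factors $1+O(t)$, so we may ignore it. All the estimates below hold with overwhelming probability.

The scalar quantities are evaluated from the local laws in \cite[Section 8]{MO}. For $\eta\asymp t$,
\[
\eta\Tr{H}\asymp1,\qquad \alpha(1,1)=1+o(1),\qquad \beta(1)=O(1),\qquad \eta\gamma\asymp1 .
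\]
So $t\Tr{H}=1$ has a solution $\eta\asymp t$, and $\sigma(1,1)\to1$.

Let $B,B'$ be bounded and deterministic with $\Tr{B}=0$. Let $\mc{B},\mc{B}'$ have $B,B'$ as their upper right blocks, and zero blocks elsewhere. The blocks of $\mc{M}$ are scalars, so those of $\mc{M}\mc{B}\mc{M}$ are traceless. Therefore $\mc{M}_{\mc{B}}=\mc{M}\mc{B}\mc{M}$. The diagonal blocks of $\mc{M}$ equal $i\mathsf{m}$, and Proposition \ref{prop:LL}(ii) gives
\[
\alpha(B',B)=-\frac1N\tr(\mc{G}\mc{B}\mc{G}\mc{B}'^*)=\mathsf{m}^2\Tr{B'^*B}+o(1),\qquad
\beta(B)=\frac{1}{2iN}\tr(\mc{G}\mc{B}\mc{G})=o(1).
\]
Taking $B=D_q-\Tr{D_q}$, we find $\sigma(1,D_q)\to0$ and $\sigma(D_p,D_q)\to(y_p,y_q)$.

Thus there are events of overwhelming probability such that every sequence of matrices $A$ chosen from them satisfies A1--A3. The convergence in Theorem \ref{thm1}, conditionally on $A$, is then uniform on these events. Their complements are negligible, because the sum in \eqref{eq:rhodef} is $O(N^{2k})$.
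\end{proof}

To compare $X$ with $X'$ we use Girko's formula, following \cite{TV15,CESedge}. Let $f_1,\dots,f_k\in C_c^\infty(\C)$ be real, and put $\Lambda_{a,\zeta}=N^{-1/2}(D_{p_a}-\zeta)-z$ for $\zeta\in\C$. Then
\[
\int f_a\,d\mc{P}^N_{p_a}=\frac{1}{4\pi}\int_{\C}\Delta f_a(\zeta)\log|\det(X+\Lambda_{a,\zeta})|^2\,d\zeta ,
\]
where $\Delta$ is now the Laplacian. Let $\omega=\epsilon/20$ and $\eta_0=N^{-1-\omega}$. Define $I_a(X)$ by the same integral, with $|\det(X+\Lambda_{a,\zeta})|^2$ replaced by $\prod_i(\eta_0^2+s_i^2)$, where the $s_i$ are the singular values of $X+\Lambda_{a,\zeta}$.

\begin{lemma}\label{lem:regularise}
For both $X$ and $X'$, the difference $I_a-\int f_a\,d\mc{P}^N_{p_a}$ tends to zero in $L^q$ for every $q\geq1$.
\end{lemma}
\begin{proof}
Let $J(\zeta)=\sum_i\log(1+\eta_0^2/s_i^2)$. It suffices to show that $\int\E J^q\,d\zeta\to0$ on bounded sets. Writing $\log|\det|$ as a sum of logarithms of distances to eigenvalues shows that $\int\E J^{2q}\,d\zeta=O(N^{4q})$. By Cauchy--Schwarz and Proposition \ref{prop:smin}(ii) or (iii), we may therefore restrict to $s_{\min}\geq N^{-D'}$ for a large $D'$. On this event
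\[
J\leq C\log N\cdot\Sigma(\eta_0),\qquad \Sigma(\eta):=\sum_i\frac{\eta^2}{\eta^2+s_i^2}=\frac{\eta}{2}\Im\tr\mc{G}.
\]
The function $\Sigma$ is increasing and at most $N$, and $\Sigma(1/N)\prec1$ by \eqref{eq:entries}. Put $\eta_1=N^{-1-\omega/2}$. If $s_{\min}\geq\eta_1$, then $\Sigma(\eta_0)\leq2(\eta_0/\eta_1)^2\Sigma(\eta_1)\prec N^{-\omega}$. The event $s_{\min}<\eta_1$ has probability $O(N^{-\omega/2})$ by Proposition \ref{prop:smin}(i), and on it we use $\Sigma(\eta_0)\prec1$.
\end{proof}

\begin{lemma}\label{lem:GFT}
We have $\E\prod_aI_a(X)-\E\prod_aI_a(X')\to0$.
\end{lemma}
\begin{proof}
We use the interpolation of \cite{KY}. For $u\in[0,1]$, let $X^u$ have i.i.d.\ entries distributed as $N^{-1/2}\chi$ with probability $u$ and as $N^{-1/2}\chi'$ otherwise. Let $X^{u,ij}(x)$ be $X^u$ with its $(i,j)$ entry replaced by $x$. Let $\Phi$ be a polynomial of degree at most $2k$ in $I_1,\dots,I_k$, and put $\Omega=(1+\sum_aI_a^2)^k$. With $\chi,\chi'$ independent of $X^u$,
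\[
\frac{d}{du}\E\Phi(X^u)=\sum_{i,j}\E\Big[\Phi\big(X^{u,ij}(N^{-1/2}\chi)\big)-\Phi\big(X^{u,ij}(N^{-1/2}\chi')\big)\Big].
\]

By \eqref{eq:entries} and the resolvent identity, with overwhelming probability the resolvents of $X^{u,ij}(x)$ at $\eta_0$ have entries $O(N^{2\omega})$. This holds for all $|x|\leq N^{-1/2+\omega}$ and all $\Lambda_{a,\zeta}$ with $\zeta$ in the support of $f_a$. A derivative of order $r\geq1$ of the regularised log-determinant, with respect to $\Re x$ and $\Im x$, is a polynomial of degree $r$ in these entries. So the derivatives of $I_a$ of order $r$ are $O(N^{2r\omega})$, and $I_a$ varies by $O(1)$ in this range of $x$. It follows that the derivatives of $\Phi$ up to order five are $O(N^{10\omega}\Omega(X^u))$.

We expand to fourth order around $x=0$. The terms of order at most three cancel, and the fourth moments differ by $O(t)$. The exceptional events, including $|x|>N^{-1/2+\omega}$, are negligible because $\|\mc{G}\|\leq N^2$ and $|I_a|\leq CN\log(N+\|X\|)$. Summing over $i$ and $j$,
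\[
\Big|\frac{d}{du}\E\Phi(X^u)\Big|\leq CN^{15\omega}(t+N^{-1/2})\,\E\Omega(X^u)\leq CN^{-\epsilon/4}\,\E\Omega(X^u).
\]
By Lemmas \ref{lem:verify} and \ref{lem:regularise}, $\E\Omega(X^0)=O(1)$. Gronwall's inequality with $\Phi=\Omega$ gives $\E\Omega(X^u)=O(1)$ for all $u$. Now take $\Phi=\prod_aI_a$.
\end{proof}

The last three lemmas show that every mixed moment of smooth linear statistics of $\mc{P}^N_1,\dots,\mc{P}^N_m$ converges to the value given by the functions $R_k$. By inclusion--exclusion, \eqref{eq:rhodef} converges for products $f=f_1\otimes\dots\otimes f_k$. The correlation measures are locally bounded, so the convergence extends to $C_c(\C^k)$ by uniform approximation.

The processes are therefore tight, and every subsequential limit has the correlation functions $R_k$. By \eqref{eq:ginibre} and Hadamard's inequality, the $k$-point function of each marginal is at most $\pi^{-k}$. So the number of points in a bounded set has all exponential moments, and the mixed moments determine the joint law. This proves Theorem \ref{thm2}. \qed

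\begin{proof}[Proof of Corollary \ref{cor:BM}]
For distinct times $\tau_1,\dots,\tau_m$ put $D_p=\sqrt{N}W_{\tau_p/N}$. With overwhelming probability, $\|D_p\|\leq C$, $|\Tr{D_p}|\leq N^{-1/2}$ and $|\Tr{D_p^*D_q}-\min(\tau_p,\tau_q)|\leq N^{-1/2}$. Theorem \ref{thm2} applies to every sequence chosen from these events, so we may condition on $W$. The limit is stationary because $R_k$ is translation invariant and the Gram matrix of the differences $y(\tau_p)-y(\tau_q)$ is unchanged by a shift in time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:two}]
Put $r=\|\xi_1-\xi_2\|^2=w+d$ and $u=w/r$. Let $x=|T_{12}|^2$ and $v=|U_{12}|^2$. Then $dT$ becomes $\pi\,dx$, the variable $v$ is uniform on $[0,1]$, and the exponent in \eqref{eq:R} is $-(x+v)r$. We also have
\[
Q_{11}Q_{22}=1+x,\qquad Q_{12}Q_{21}=x,\qquad \frac{U_{11}U_{22}}{\det U}=1-v,\qquad \frac{U_{12}U_{21}}{\det U}=-v .
\]
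Order the indices as $(1,1),(2,2),(1,2),(2,1)$, and let $n=(\xi_2-\xi_1)/\sqrt{r}$. The determinant in \eqref{eq:R} is $r^2$ times the determinant of $U\otimes Q$ with its off-diagonal $2\times2$ blocks multiplied by $(e,n)$ and $(n,e)$. After division by $(\det U)^2$, the latter is a quadratic polynomial in $|(e,n)|^2=u$. Its value at $u=1$ is $1$. The diagonal blocks give its value $(1+x-v)^2$ at $u=0$, and the off-diagonal blocks give its leading coefficient $(x+v)^2$. With $h(r)=(1-e^{-r})/r^2$, we obtain
\begin{align*}
\pi^2R_2&=r^2\int_0^\infty\!\!\int_0^1e^{-(x+v)r}\big[(1-u)(1+x-v)^2-u(1-u)(x+v)^2+u\big]\,dv\,dx\\
&=(1-u)(1+2h)-u(1-u)r^2h''+ur^2h .
\end{align*}
Since $(r^2h)''=r^2h-1$, this equals $1+2h+4wh'+w^2h''$, which is \eqref{eq:two}.
\end{proof}

\end{document}
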